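\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dz}{\partial_z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\sN}{\mathsf N}
\newcommand{\sT}{\mathsf T}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{The vanishing viscosity limit for the free boundary problem of three-dimensional compressible flows with physical vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the inviscid limit of the isentropic compressible Navier--Stokes equations, with constant viscosity coefficients of size $\nu$, for a bounded mass of gas surrounded by vacuum. For every $\gamma>1$, we prove that each smooth three-dimensional Euler flow with a physical vacuum boundary is, on any compact interval of its existence, a limit of solutions to the viscous free boundary problem with prepared initial data. No symmetry, smallness or analyticity is assumed. The viscous velocities are uniformly Lipschitz and converge uniformly at the rate $\nu^{(\gamma-1)/(2\gamma-1)}$. This rate is attained whenever the Euler flow has nonzero shear stress on its boundary. The proof uses the enthalpy as the coordinate across the boundary. In this coordinate the density separates near the vacuum as in a hydrostatic atmosphere, except in a very thin sublayer. This leads to two nested boundary layers and to an energy estimate whose growth rate does not depend on $\nu$.

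\medskip
\noindent{\bf Keywords:} Inviscid limit, Compressible flows, Free boundary problem, Physical vacuum, Boundary layers, Hydrostatic balance

\noindent{\bf MSC2020:} 35Q35, 35R35, 76N10, 76N20
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Viscous and inviscid flows with physical vacuum}

An isentropic gas which occupies a bounded moving domain $\Omega(t)\subset\mathbb R^3$ is described by
\begin{equation*}\tag{CNS}\label{CNS}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0 & \text{in }\Omega(t),\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=\nu\dv S(u) & \text{in }\Omega(t),\\
\rho=0,\quad \nu S(u)\vec N=0 & \text{on }\partial\Omega(t),
\end{cases}
\end{equation*}
where $\partial\Omega(t)$ has normal $\vec N$ and moves with the velocity $u$. Here
\[
p=\tfrac{\gamma-1}{\gamma}\rho^\gamma,\qquad S(u)=\mu(\nabla u+\nabla u^\top)+\lambda(\dv u)\mathbb I,
\]
with constants $\gamma>1$, $\mu>0$ and $2\mu+3\lambda\ge0$. The case $\nu=0$ is the compressible Euler system. The boundary is a physical vacuum if the enthalpy $h=\rho^{\gamma-1}$ satisfies
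\begin{equation}\label{PV}
C^{-1}\operatorname{dist}(x,\partial\Omega(t))\le h\le C\operatorname{dist}(x,\partial\Omega(t)).
\end{equation}
Gaseous stars and polytropic atmospheres behave in this way. T.-P. Liu \cite{Liu} observed that the usual hyperbolic theory fails under \eqref{PV}.

For $\nu=0$, local well-posedness in three dimensions is due to Coutand and Shkoller \cite{CS}, Jang and Masmoudi \cite{JM}, and Ifrim and Tataru \cite{IT}. For fixed $\nu>0$, one-dimensional and spherically symmetric motions are studied in \cite{LXY,Jang,LXZ}; see \cite{CZZ} for degenerate viscosities. Gui, Wang and Wang \cite{GWW} constructed local solutions without symmetry, again for fixed viscosity.

The limit $\nu\to0$ with a free surface was justified for incompressible fluids by Masmoudi and Rousset \cite{MR}; see also \cite{WX}. Mei, Wang and Xin \cite{MWX} treated compressible fluids whose density is positive up to the surface. With vacuum, spherically symmetric weak solutions have been obtained as inviscid limits by compensated compactness, e.g., in \cite{CHWY}. Recently Hu, Xin and Yuan \cite{HXY} established the inviscid limit for spherically symmetric expanding solutions with degenerate viscosities.

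These results leave open whether a general smooth Euler flow with physical vacuum is a limit of solutions to \eqref{CNS}. We are not aware of any general construction of such solutions on a time interval independent of $\nu$. The difficulty is that viscosity is never a small perturbation at the boundary: $\nu/\rho$ is unbounded there, and a stress of size $\nu$ exceeds the pressure. Moreover, the inviscid theory controls $\nabla u$ through many weighted normal derivatives, and a boundary layer destroys these bounds.

In this paper we answer the question affirmatively, for all $\gamma>1$ and on the whole interval on which the Euler flow is smooth. The viscous initial data depend on $\nu$ and converge to the Euler data; see Remark \ref{rm:data}, below.

\subsection{The enthalpy coordinate and the reformulated system}

Our coordinate is a Lagrangian analogue of that of Liu, Titi and Xin \cite{LTX}. For a compressible primitive model of the atmosphere, they take the normalized enthalpy as the vertical coordinate $z$. By the hydrostatic balance, the density becomes $z^{1/(\gamma-1)}$ times a function of time and the horizontal variables. Horizontal derivatives then never fall on the singular factor. System \eqref{CNS} is not hydrostatic, but a thin layer along its boundary almost is, with the acceleration of the boundary in place of gravity. We use the initial enthalpy as the coordinate across this layer.

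Set $\kappa=\gamma-1$ and $\alpha=1/\kappa$. Let $\Omega$ be a smooth bounded domain, and let $w\in C^\infty(\overline\Omega)$ be the initial enthalpy of the Euler flow. Thus $w>0$ in $\Omega$, while $w=0$ and $\nabla w\neq0$ on $\partial\Omega$. Put $\rho_0=w^\alpha$. For a flow map $x=\eta(t,y)$, $y\in\Omega$, we write
\[
v=\eta_t,\quad J=\det\nabla\eta,\quad \rho=\frac{\rho_0}J,\quad h=wJ^{-\kappa},\quad p=\frac{w^{\alpha+1}J^{-\gamma}}{\alpha+1}.
\]
Also $\nabla_x=(\nabla\eta)^{-\top}\nabla$, $\cof\nabla\eta=J(\nabla\eta)^{-\top}$ and $S=S(u)\circ\eta$. Then \eqref{CNS} becomes
\begin{equation}\label{LNS}
\begin{cases}
\rho_0\eta_{tt}+\dv\bigl((p\mathbb I-\nu S)\cof\nabla\eta\bigr)=0&\text{in }\Omega,\\
\nu S(\cof\nabla\eta)\nabla w=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Note that $\dv(p\cof\nabla\eta)=\rho_0\nabla_xh$.

A {\it smooth Euler flow} on $[0,T]$ is a solution $\bar\eta\in C^\infty([0,T]\times\overline\Omega)$ of $\eta_{tt}+\nabla_xh=0$ such that $\bar\eta(0)=\mathrm{id}$ and each $\bar\eta(t)$ is an embedding of $\overline\Omega$. Its associated quantities carry a bar. By \cite[Theorems 2 and 4]{IT}, such a flow exists for a short time for any $w$ as above and any initial velocity in $C^\infty(\overline\Omega)$. By time reversal, we may therefore extend $\bar\eta$ to $[-\tau,T]$ for some $\tau>0$.

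Now let $z:=w$. In a collar $\mathcal C=\{0<z<z_0\}$ put $\dz=|\nabla w|^{-2}\nabla w\cdot\nabla$, and extend local coordinates $y'=(y^1,y^2)$ on $\partial\Omega$ as constants along $\dz$. The indices $a,b$ refer to these coordinates and are summed when repeated. We take $(y',z)$ positively oriented and write $dy=\omega\,dy'dz$. Define
\begin{equation}\label{nF}
F=\dz\eta,\qquad n=(\cof\nabla\eta)\nabla w=\omega^{-1}\partial_1\eta\times\partial_2\eta,\qquad\text{so that}\quad J=n\cdot F.
\end{equation}
For a matrix field $G$ one has
\[
\dv G=\dz(G\nabla w)+\dv'G,
\]
where $\dv'$ is a first order operator in $\partial_1,\partial_2$ with smooth coefficients. In particular, $\dv'$ commutes with all powers of $z$. A star denotes the trace at $z=0$ of an Euler quantity, e.g., $\eta_*,v_*,n_*,J_*$.

To prepare the data, we switch the viscous force on before $t=0$. Fix a smooth $\chi(t)$ with $\chi=0$ for $t\le-\tau/2$ and $\chi=1$ for $t\ge0$, and let
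\[
\Pi=(p\mathbb I-\nu S)\cof\nabla\eta+\nu(1-\chi)\bar S\cof\nabla\bar\eta,\qquad \cR(\eta)=\rho_0\eta_{tt}+\dv\Pi .
\]
We shall solve
\begin{equation}\label{weak}
\int_\Omega(\rho_0\eta_{tt}\cdot\varphi-\Pi:\nabla\varphi)\,dy=0\quad\text{for all }\varphi\in H^1(\Omega),
\end{equation}
with $\eta=\bar\eta$ for $t\le-\tau/2$. For $t\ge0$ this is exactly \eqref{LNS}.

Two lengths appear:
\begin{equation}\label{scales}
\delta=\nu^{\frac1{\alpha+2}}=\nu^{\frac{\gamma-1}{2\gamma-1}},\qquad \ell=\nu^{\frac1{\alpha+1}}=\nu^{\frac{\gamma-1}{\gamma}}\ll\delta .
\end{equation}
At $z\sim\delta$ viscosity balances inertia, and there is a shear layer. At $z\sim\ell$ it balances the pressure, and there is a density layer. For $\ell\ll z\ll1$ the hydrostatic balance gives the separated form $\rho\approx z^\alpha/j(t,y')$. The main step is to continue this separated density down to $z=0$ and to use the resulting flow to define the energy.

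Several tools come from earlier work. The combination of high order approximate solutions with a linear stability estimate follows Gu\`es \cite{Gues} and Grenier and Gu\`es \cite{GG}. We use Alinhac's good unknown \cite{Al} and, as in \cite{MR}, the regularity of the displacement supplied by the dissipation. The inviscid part of our energy is the linearized energy of \cite{IT}. Lie derivatives along measure preserving fields were used by Lindblad \cite{Lin}, and conormal derivatives were applied to \eqref{CNS} in \cite{GWW}.

Section \ref{sec:pre} contains the notations and the main theorems. Approximate solutions of every order are built in section \ref{sec:approx}, and the linearized problem around them is estimated in section \ref{sec:apriori}. The exact solutions are obtained in section \ref{sec:exist}, and their layers are described in section \ref{sec:sharp}.

\section{Preliminaries and main theorems}\label{sec:pre}

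\subsection{Notations and conormal classes}

Throughout, $\nu$ is small, and constants in $\lesssim$ and $O(\cdot)$ do not depend on $\nu$. A function is {\it causal} if it vanishes for $t\le-\tau/2$. We fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$, and put $\varsigma=1-\zeta(3z/z_0)$.

Let $\mathcal Z$ consist of $\partial_t$ and the vector fields
\[
\rho_0^{-1}\curl(w^{\alpha+1}A)=(\alpha+1)\nabla w\times A+w\curl A,\qquad A\in\{e_k,\ y_je_k\}_{1\le j,k\le3},
\]
written in Cartesian coordinates. The flows of these fields preserve $\Omega$ and the measure $\rho_0\,dy$. Their smooth linear combinations include $\nabla w\times e_k$ and $we_k$, hence all smooth fields tangent to $\partial\Omega$. In $\mathcal C$ we may thus use $\partial_t,\partial_a,z\dz$ instead. A product of $|\beta|$ fields from $\mathcal Z$ is denoted by $Z^\beta$.

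A {\it weight} is a positive function built from $z$ and $\nu$ by sums, products and real powers. For a weight $m$, we write $f\in\cO(m)$ if $f$ is smooth in $[-\tau,T]\times\Omega$, or in the region under consideration, and
\[
|Z^\beta f|\le C_\beta\,m\quad\text{for all }\beta,\text{ uniformly in }\nu .
\]
If $m$ does not depend on $z$, then $f\in\cO^1(m)$ means $f,\nabla f\in\cO(m)$. Let $\cI f=\int_0^zf\,dz'$. The following facts are used without further comment.
\begin{itemize}
\item $\cO(m_1+m_2)=\cO(m_1)+\cO(m_2)$, as one sees by multiplying with $m_i/(m_1+m_2)$.
\item $\cO(mz)\subset\cO^1(m)$. If $f\in\cO^1(m)$, then $f-f|_{z=0}\in\cO(mz)$.
\item $\cI$ maps $\cO(m)$ to $\cO(\cI m)$, since $z\dz\cI f=\cI(f+z\dz f)$.
\item For $q>0$ and $m$ independent of $z$, the map $f\mapsto z^{-q}\cI(z^{q-1}f)=\int_0^1r^{q-1}f(rz)\,dr$ and its inverse $z\dz+q$ preserve $\cO(m)$ and $\cO^1(m)$.
\end{itemize}
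The two layers are measured by
\[
\Lambda=\frac{\delta^2}{(z+\delta)^2},\qquad\theta=\frac{\nu}{\nu+z^{\alpha+1}} .
\]
Since $\nu z^{-\alpha-1}=z(\delta/z)^{\alpha+2}$ and $\alpha>0$, one has
\begin{equation}\label{weights}
\theta\lesssim\Lambda,\qquad \cI\Lambda\le\delta,\qquad\int_z^\infty\Lambda=\frac{\delta^2}{z+\delta},\qquad\int_z^\infty\theta\lesssim(z+\ell)\theta\lesssim\ell .
\end{equation}
Moreover, $\theta\lesssim z$ for $z\ge\delta$, and $z\lesssim\theta$ for $z\le2\delta$.

\subsection{Column forces and energy forms}

For a vector field $k$ in $\mathcal C$, the function
\begin{equation}\label{column}
k\cdot\Pi\nabla w+\cI\bigl(\rho_0k\cdot\eta_{tt}+k\cdot\dv'\Pi-\dz k\cdot\Pi\nabla w\bigr)
\end{equation}
has $z$-derivative $k\cdot\cR(\eta)$, and its first term records the boundary condition. We call it $\sN$ for $k=n$ and $\sT_a$ for $k=\partial_a\eta$. These are the unbalanced normal and tangential forces on the column of gas between the boundary and the level $z$. The $\sT_a$ are the components of a covector $\sT$ on $\partial\Omega$, depending on $t$ and $z$.

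Write $F=J|n|^{-2}n+F^b\partial_b\eta$ and $M=(\nabla v)(\nabla\eta)^{-1}$. Then $M\partial_a\eta=\partial_av$, $MF=F_t$, $\operatorname{tr}M=J_t/J$ and $n_t=(\operatorname{tr}M)n-M^\top n$. With $\mu_1=2\mu+\lambda>0$, it follows that
\begin{align}
\sN&=|n|^2\Bigl(p-\nu\mu_1\frac{J_t}J\Bigr)+\nu\,n\cdot\bigl(2\mu n_t+(1-\chi)\bar S\bar n\bigr)\nonumber\\
&\quad+\cI(z^\alpha n\cdot\eta_{tt})+\cI(z^{\alpha+1}E_1+\nu E_2),\label{N}\\
\sT_a&=\cI(z^\alpha\Theta_a)-\nu\mu\frac{|n|^2}J\,\partial_a\eta\cdot(F_t-F^b\partial_bv)\nonumber\\
&\quad-\nu\bigl(\mu\,n\cdot\partial_av-(1-\chi)\partial_a\eta\cdot\bar S\bar n\bigr)+\nu\,\cI E_3,\label{T}
\end{align}
where
\begin{equation}\label{Theta}
\Theta_a=\partial_a\eta\cdot(\eta_{tt}+\nabla_xh)=\partial_a\eta\cdot\eta_{tt}+z\,\partial_aJ^{-\kappa}.
\end{equation}
The $E_i$ are polynomials, with smooth coefficients, in $J^{-1}$, $J^{-\gamma}$ and $Z^\beta\nabla\eta$, $|\beta|\le2$. The full factor $z^{\alpha+1}$ in front of $E_1$ and the factor $z$ in \eqref{Theta} are due to the enthalpy coordinate.

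Next we linearize the pressure. The derivative of $\eta\mapsto\nabla_xh$ in the direction $\xi$ is $-\nabla_x\cD\xi+(\nabla_x^2h)\xi$, where
\begin{equation}\label{D}
\cD\xi=\xi\cdot\nabla_xh+\kappa h\dv_x\xi=\kappa h\,\mathfrak dX,\qquad X=(\nabla\eta)^{-1}\xi,\quad \mathfrak dX=\frac{\dv(\rho_0X)}{\rho_0}.
\end{equation}
Let $Q_\eta(\xi,\varphi)$ be the derivative of $-\int p\cof\nabla\eta:\nabla\varphi\,dy$ in the direction $\xi$. If $\nabla\eta$ and $\nabla_xh$ are Lipschitz and $J\gtrsim1$, integration by parts gives
\begin{equation}\label{Q}
Q_\eta(\xi,\varphi)=\int_\Omega\rho_0\Bigl(\frac\alpha h\,\cD\xi\,\cD\varphi+\varphi\cdot(\nabla_x^2h)\xi\Bigr)dy .
\end{equation}
This holds first for smooth $\xi,\varphi$, and then in $H^1$ because $H^1\subset L^2(z^{\alpha-1}dy)$.

The viscous form is
\[
\mathfrak a_\eta(\xi,\varphi)=\int_\Omega\bigl(\mu(\nabla_x\xi+\nabla_x\xi^\top):\nabla_x\varphi+\lambda\dv_x\xi\dv_x\varphi\bigr)J\,dy.
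\]
We recall the trace-free Korn inequality \cite{Dain}. On a bounded Lipschitz domain in $\mathbb R^3$,
\[
\|\varphi\|_{H^1}\lesssim\|\varphi\|_{L^2}+\|\nabla\varphi+\nabla\varphi^\top-\tfrac23(\dv\varphi)\mathbb I\|_{L^2}.
\]

\begin{lemma}\label{lm:korn}
Suppose that $|Z^\beta(\eta-\bar\eta)|\lesssim\delta$ for $|\beta|\le1$, $|\nabla\eta|\lesssim1$ and $J\gtrsim1$. Then $\eta(t)$ is bi-Lipschitz, uniformly in $t$ and small $\nu$, and
\begin{equation}\label{korn}
\|\varphi\|_{H^1}^2\lesssim\mathfrak a_\eta(\varphi,\varphi)+\int_\Omega\rho_0|\varphi|^2dy .
\end{equation}
\end{lemma}

\begin{proof}
Extend $\bar\eta(t)$ to an embedding of a neighborhood of $\overline\Omega$, and let $\Xi=\bar\eta^{-1}\circ\eta$. Since $|\Xi-\mathrm{id}|\lesssim\delta$, only nearby pairs of points need be considered. Away from $\partial\Omega$, $\Xi$ is $C^1$-close to the identity. In the coordinates $(y',z)$, we have $\partial_a\Xi=e_a+O(\delta)$ and $|\dz\Xi|\lesssim1$. Hence $J\gtrsim1$ implies $\dz\Xi^3\gtrsim1$. The increments between two points therefore satisfy
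\[
|\Delta\Xi^3|\ge c|\Delta z|-C\delta|\Delta y'|,\qquad|\Delta(\Xi^1,\Xi^2)|\ge\tfrac12|\Delta y'|-C|\Delta z|,
\]
which proves the first claim.

The boundary of $\eta(t,\Omega)$ is $O(\delta)$-close in $C^1$ to that of $\bar\eta(t,\Omega)$. Thus the Korn constant of $\eta(t,\Omega)$ is uniformly bounded. Changing variables and using $\|\varphi\|_{L^2}^2\le\epsilon\|\nabla\varphi\|_{L^2}^2+C_\epsilon\int\rho_0|\varphi|^2$ yields \eqref{korn}.
\end{proof}

\subsection{Main theorems}

In the statements, the Eulerian fields $\bar u$ and $\bar h$ are extended smoothly across the boundary of the Euler domain.

\begin{theorem}[Inviscid Limit]\label{thm:main}
Let $\gamma>1$, $\mu>0$, $2\mu+3\lambda\ge0$, and let $N\ge4$ be an integer. Let $\bar\eta$ be any smooth Euler flow on $[0,T]$. There are $\nu_0,C>0$ such that, for $0<\nu\le\nu_0$, system \eqref{LNS} has a classical solution $\eta^\nu$ on $[0,T]$ with the following properties.

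\noindent{\bf I.} The maps $\eta^\nu(t)$ are uniformly bi-Lipschitz, and
\[
C^{-1}\le J^\nu\le C,\qquad|Z^\beta\nabla\eta^\nu|+|Z^\beta\nabla v^\nu|\le C\quad(|\beta|\le N).
\]
In particular, the velocity is Lipschitz and \eqref{PV} holds, uniformly in $\nu$. The solution is unique among those with the same initial data and with $\nabla\eta,\nabla v,J^{-1}$ bounded.

\noindent{\bf II.} On $[0,T]\times\Omega$,
\begin{gather*}
|Z^\beta(\eta^\nu-\bar\eta)|+|Z^\beta(v^\nu-\bar v)|\le C\delta\quad(|\beta|\le N),\\
|\nabla(\eta^\nu-\bar\eta)|+|\nabla(v^\nu-\bar v)|\le C(\delta+\Lambda),\qquad|J^\nu-\bar J|\le C(\delta+\theta).
\end{gather*}
Consequently, the two free boundaries stay within distance $C\delta$ of each other. On $\Omega^\nu(t)=\eta^\nu(t,\Omega)$ the Eulerian fields satisfy
\[
|u^\nu-\bar u|+|h^\nu-\bar h|\le C\nu^{\frac{\gamma-1}{2\gamma-1}} .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
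This is deduced in section \ref{sec:exist} from Propositions \ref{prop:approx} and \ref{prop:linear}, below.
\end{proof}

\begin{theorem}[Boundary Layers]\label{thm:layers}
Let $\eta^\nu$ be the solutions constructed for Theorem \ref{thm:main}, and let $e=n_*/|n_*|$.

\noindent{\bf I.} If $e\times S_*e\neq0$ at some $(t_0,y_0)\in[0,T]\times\partial\Omega$, then for some $c>0$ and all small $\nu$,
\[
\|(u^\nu-\bar u)(t_0)\|_{L^\infty(\Omega^\nu(t_0))}\ge c\,\nu^{\frac{\gamma-1}{2\gamma-1}} .
\]
\noindent{\bf II.} For $\sigma\ge0$, let $Y(t,y',\sigma)$ solve
\[
\frac{\mu_1}\gamma Y_t+\frac{\sigma(Y-1)}{(\alpha+1)J_*^\gamma}+\chi\,(e\cdot S_*e)\,Y=0,\qquad Y|_{t=-\tau}=1 .
\]
Then $J^\nu=\bar J\,Y(t,y',z^{\alpha+1}/\nu)^{1/\gamma}+O(\delta)$ in $\mathcal C$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:layers}]
See section \ref{sec:sharp}.
\end{proof}

\begin{remark}\label{rm:data}
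The viscous initial data are part of the conclusion. They are $O(\delta)$-close to the Euler data and already contain the two layers. Some preparation is necessary for solutions that are classical up to $t=0$, because general Euler data violate the stress condition in \eqref{CNS}. We make no claim for fixed incompatible data, where an initial layer has to be analyzed as well.
\end{remark}

\begin{remark}
Take $\sigma=0$ in part II of Theorem \ref{thm:layers}. Along boundary particles, $\rho^\nu/\bar\rho=\bar J/J^\nu$ tends to $\exp(\mu_1^{-1}\int_{-\tau}^t\chi\,e\cdot S_*e\,dt')$. So \eqref{PV} holds uniformly, but the slope of the enthalpy at the boundary does not in general converge to its inviscid value.
\end{remark}

\section{Approximate solutions}\label{sec:approx}

In this section, $m\in(0,1]$ is a power of $\delta$. We write $\psi\in\cB(m)$ if $\psi$ is causal, vanishes for $z\ge2z_0/3$, and
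\[
\psi\in\cO\Bigl(\frac{m\delta^2}{z+\delta}\Bigr),\qquad\dz\psi\in\cO(m\Lambda).
\]
A flow $\eta$ is {\it admissible} if $\eta-\bar\eta$ is causal, $\eta-\bar\eta\in\cB(1)+\cO^1(\delta)$, and $J\gtrsim1$. Then $\sN,\sT,\cR$ are causal, and all splittings below are taken causal. We say that an admissible flow has an {\it error of size $m$} if
\begin{equation}\label{err}
\sN\in\cO\bigl(m(\nu+z^{\alpha+1})\bigr),\qquad\sT\in z^{\alpha+1}\cO^1(m)+\cO(m\nu)
\end{equation}
in $\mathcal C$, and $\cR\in\cO(m)$ in $\{z>z_0/3\}$. It has a {\it layer error of size $m$} if
\begin{equation}\label{lerr}
\begin{gathered}
\sN\in\cO\bigl(m(\nu+(\Lambda+\delta)z^{\alpha+1})\bigr),\\
\sT\in z^{\alpha+1}\cO^1(m\delta)+\cO\bigl(m\delta^2(z+\delta)^\alpha\bigr)
\end{gathered}
\end{equation}
in $\mathcal C$, and $\cR\in\cO(m\delta)$ in $\{z>z_0/3\}$. For $\bar\eta$ we have $\sN,\sT,\cR\in\cO(\nu)$, and $\nu\le\delta^2(z+\delta)^\alpha$. So $\bar\eta$ has a layer error of size $1$. Our goal is the following.

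\begin{proposition}\label{prop:approx}
For every integer $k\ge1$ and all small $\nu$, there is an admissible flow $\eta^k$ with an error of size $\delta^k$.
\end{proposition}

It follows by applying Propositions \ref{prop:inner} and \ref{prop:outer}, below, alternately, starting from $\bar\eta$.

\subsection{The density layer and the shear layer}

We begin with a problem on the half-line $s>0$, in which $y'$ is a parameter. Here $\cO$ and $\cI$ refer to $s$ in place of $z$.

\begin{lemma}\label{lm:heat}
Let $A(t,y')$ be a smooth matrix, let $c\in\cO(1)$ be a scalar with $c\gtrsim1$, and let $r\in\cO((1+s)^\alpha)$ be causal. Then
\begin{equation}\label{heat}
\cI\bigl(s^\alpha(V_t+AV)\bigr)-c\,\partial_sV=r
\end{equation}
has a causal solution with $V\in\cO((1+s)^{-1})$ and $\partial_sV\in\cO((1+s)^{-2})$.
\end{lemma}

\begin{proof}
Let $V^0$ be the causal solution of $V^0_t+AV^0=s^{-\alpha}\partial_s(\zeta(s)r)$. It vanishes for $s\le1$ and obeys the required bounds. The difference $V-V^0$ has to solve \eqref{heat} with right-hand side $(1-\zeta)r+c\,\partial_sV^0$. We may therefore assume that $r\in\cO((1+s)^{-2})$.

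Let $\mathcal H$ be the space with norm $(\int_0^\infty s^\alpha|\varphi|^2+|\partial_s\varphi|^2)^{1/2}$. It embeds in $L^\infty(0,\infty)$. Consider
\[
\int_0^\infty s^\alpha(V_t+AV)\cdot\varphi+c\,\partial_sV\cdot\partial_s\varphi\,ds=\int_0^\infty s^\alpha f\cdot\varphi-r\cdot\partial_s\varphi\,ds,\qquad\varphi\in\mathcal H.
\]
For $f=0$ this implies \eqref{heat}. Galerkin's method with $\varphi=V$ gives a unique causal solution, and
\[
\|V\|_{L^2_t\mathcal H}\lesssim\|s^{\alpha/2}f\|_{L^2_{t,s}}+\|r\|_{L^2_{t,s}}.
\]
Applying $Z=\partial_t$ or $\partial_a$ to the equation adds $-(ZA)V$ to $Zf$, and $(Zc)\partial_sV$ to $Zr$. For $Z=s\partial_s$ we use $Z\cI(s^\alpha B)=\cI(s^\alpha ZB)+(\alpha+1)\cI(s^\alpha B)$ and eliminate the last term by the equation. The additional sources are then $\cO(1)$ multiples of $\partial_sV$, $r$ and $f$. Difference quotients and induction now bound every $Z^\beta V$ in $L^2_t\mathcal H$, uniformly in $y'$. Hence $V\in\cO(1)$.

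For $s\le1$, \eqref{heat} gives $\partial_sV\in\cO(1)$. For $s\ge1$ it gives
\[
V_t+AV=s^{-\alpha}\partial_s(c\,\partial_sV+r)\in\cO(s^{-2}),
\]
so $V\in\cO(s^{-2})$ there.
\end{proof}

\begin{proposition}\label{prop:inner}
Suppose that either $\eta=\bar\eta$ and $m=1$, or $\eta$ is admissible with a layer error of size $m\le\delta$. Then there is $\psi\in\cB(m)$ such that $\eta+\psi$ is admissible and has an error of size $m\delta$.
\end{proposition}

\begin{proof}
First consider any $\psi\in\cB(m)$, and let primes refer to $\eta+\psi$. The quantities $\partial_a\eta,v,\eta_{tt},n$ differ from their Euler traces by $\cO(z+\delta)$. Adding $\psi$ changes them by $\cO(m\delta^2/(z+\delta))\subset\cO(m\delta)$, and changes $\nabla\eta$ by $\cO(m\Lambda)$. Thus \eqref{nF} gives
\begin{equation}\label{dJ}
J'=J+n_*\cdot\dz\psi+\cO(m\delta).
\end{equation}
Provided $J'\gtrsim1$, \eqref{N}--\eqref{Theta} and $\cI\Lambda\le\delta$ yield
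\begin{align}
\sN'-\sN&=|n|^2\Bigl(p'-p-\nu\mu_1\partial_t\log\frac{J'}J\Bigr)+\cO\bigl(m\delta(\nu+z^{\alpha+1})\bigr),\label{dN}\\
\sT'-\sT&\in\cO\bigl(m\delta^2(z+\delta)^\alpha\bigr).\label{dT}
\end{align}
Where $z\gtrsim1$, we have $\psi\in\cO(m\delta^2)$, and all errors remain in $\cO(m\delta)$. It therefore suffices to verify \eqref{err}, with $m\delta$ in place of $m$, where $\varsigma=1$.

\medskip\noindent{\bf The density layer.}
Split $\sN=|n|^2r+\cO(m\delta z^{\alpha+1})$ with $r\in\cO(m(\nu+\Lambda z^{\alpha+1}))$. If $\eta=\bar\eta$, take $r=|n|^{-2}\sN\in\cO(\nu)$. In both cases
\[
p-r\in\cO(\nu+z^{\alpha+1}),\qquad p-r\ge cz^{\alpha+1}-C\nu.
\]
Let $U$ be the causal solution of
\begin{equation}\label{ode}
\frac{\nu\mu_1}\gamma U_t+(p-r)U=r .
\end{equation}
By Duhamel's formula, a right-hand side bounded by $q(z)$ produces a solution bounded by $Cq/(\nu+z^{\alpha+1})$. Differentiating \eqref{ode} and arguing by induction, we get $U\in\cO(m(\theta+\Lambda))=\cO(m\Lambda)$. If $\eta=\bar\eta$, then $U\in\cO(\theta)$.

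Moreover, $1+U\gtrsim1$. This is clear when $m\le\delta$. When $\eta=\bar\eta$, it follows from $U_t\ge-C(1+U)$, which holds whenever $-1<U\le0$.

Now set
\[
u_1=J\bigl((1+U)^{1/\gamma}-1\bigr),\qquad\psi=-\frac{n_*}{|n_*|^2}\int_z^{z_0}\varsigma u_1\,dz' .
\]
Then $\psi\in\cB(m)$ by \eqref{weights}, and $J'=J+\varsigma u_1+\cO(m\delta)\gtrsim1$ by \eqref{dJ}. Where $\varsigma=1$, the bracket in \eqref{dN} equals
\[
-\frac{pU+\gamma^{-1}\nu\mu_1U_t}{1+U}=-r
\]
up to $\cO(m\delta(\nu+z^{\alpha+1}))$. Hence $\sN'\in\cO(m\delta(\nu+z^{\alpha+1}))$. By \eqref{dT}, $\sT'$ still satisfies \eqref{lerr}. We rename $\eta+\psi$ as $\eta$.

\medskip\noindent{\bf The shear layer.}
Next take $\psi=X^b\partial_b\eta_*\in\cB(m)$, and let $V=X_t$. Since $n_*\cdot\psi=0$, \eqref{dJ} gives $J'-J\in\cO(m\delta)$. By \eqref{dN}, the bound just obtained for $\sN$ is preserved. From \eqref{Theta},
\[
\Theta_a'-\Theta_a=\partial_a\eta_*\cdot\psi_{tt}+\partial_a\psi\cdot\partial_t^2\eta_*+\cO\bigl(m\delta(z+\delta)\bigr).
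\]
The Euler equation gives $\partial_b\eta_*\cdot\partial_t^2\eta_*=0$. So the term containing $\partial_aX^b$ vanishes, and the terms containing $X^b$ add up to $X^b\partial_b(\partial_a\eta_*\cdot\partial_t^2\eta_*)=0$. With $g_{ab}=\partial_a\eta_*\cdot\partial_b\eta_*$ and $k_{ab}=\partial_a\eta_*\cdot\partial_bv_*$, we are left with
\[
\Theta'_a-\Theta_a=g_{ab}V_t^b+2k_{ab}V^b+\cO\bigl(m\delta(z+\delta)\bigr).
\]
Also, $F^b$ changes by $\dz X^b+\cO(m\delta)$. Therefore $F_t-F^b\partial_bv$ changes by $\dz V^b\partial_b\eta_*+\cO(m\delta)$. Using \eqref{T} and $\delta z^{\alpha+1}\le\nu+z^{\alpha+2}$, we obtain
\[
\sT'-\sT=g\Bigl[\cI\bigl(z^\alpha(V_t+2g^{-1}kV)\bigr)-\nu\mu\frac{|n_*|^2}J\dz V\Bigr]+\cO\bigl(m\delta(\nu+z^{\alpha+2})\bigr).
\]

Write $\sT\in r+z^{\alpha+1}\cO^1(m\delta)$, where now $r\in\cO(m\delta^2(z+\delta)^\alpha)$. We want the square bracket to equal $-g^{-1}r$ where $\varsigma=1$. Put $z=\delta s$, and let $\widetilde V$ be given by Lemma \ref{lm:heat} with $A=2g^{-1}k$, with $c=\mu|n_*|^2(\varsigma J^{-1}+1-\varsigma)$, and with right-hand side
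\[
-(m\nu)^{-1}\varsigma g^{-1}r\in\cO((1+s)^\alpha).
\]
This construction does not depend on the chart on $\partial\Omega$. Since $\delta^{\alpha+2}=\nu$, the choice $X=m\delta\,\varsigma\int_{-\tau}^t\widetilde V\,dt'$ has the desired property, and it gives $\psi\in\cB(m)$. Hence $\sT'\in z^{\alpha+1}\cO^1(m\delta)+\cO(m\delta\nu)$.
\end{proof}

\subsection{The inviscid correction}

In the next lemma, $\nabla_x$, $\cD$, $h$ and $J$ refer to $\bar\eta$.

\begin{lemma}\label{lm:euler}
Let $f\in\cO(1)$ be causal, with $\partial_a\bar\eta\cdot f\in\cO^1(1)$ in $\mathcal C$. Then
\begin{equation}\label{LE}
\xi_{tt}-\nabla_x\cD\xi+(\nabla_x^2h)\xi=f
\end{equation}
has a causal solution $\xi\in\cO^1(1)$.
\end{lemma}

\begin{proof}
Let $\xi=X^j\partial_j\bar\eta$ and $q=\cD\xi=\kappa h\,\mathfrak dX$. Since $\bar\eta_{tt}=-\nabla_xh$, equation \eqref{LE} reads, in any coordinates,
\begin{equation}\label{LX}
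g_{ij}X^j_{tt}+2k_{ij}X_t^j-\partial_iq=\partial_i\bar\eta\cdot f,\qquad g_{ij}=\partial_i\bar\eta\cdot\partial_j\bar\eta,\quad k_{ij}=\partial_i\bar\eta\cdot\partial_j\bar v .
\end{equation}

\noindent{\bf Conormal estimates.}
Let $\mathcal V$ be the completion of $C^\infty(\overline\Omega;\mathbb R^3)$ in the norm $(\int\rho_0(|X|^2+w|\mathfrak dX|^2))^{1/2}$. It does not depend on time. Consider
\begin{equation}\label{LXw}
\int\rho_0\bigl((gX_{tt}+2kX_t)\cdot\varphi+\kappa h\,\mathfrak dX\,\mathfrak d\varphi\bigr)=\int\rho_0(f_1\cdot\varphi+wf_2\,\mathfrak d\varphi),\qquad\varphi\in\mathcal V,
\end{equation}
where $f_1$ and $\sqrt wf_2$ are causal and smooth in $t$ with values in $L^2(\rho_0dy)$. Test the Galerkin approximations with $X_t$, integrating the $f_2$ term by parts in time. Do the same after differentiating in $t$. This gives a unique causal solution $X\in C^\infty_t\mathcal V$, each of whose seminorms is bounded by finitely many seminorms of the data. We take $f_1=(\nabla\bar\eta)^\top f$ and $f_2=0$.

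The flow of a spatial field $Z\in\mathcal Z$ preserves $\rho_0dy$. Pull-back by this flow therefore acts on $\mathcal V$ and commutes with $\mathfrak d$. Difference quotients show that the Lie derivative $\mathcal L_ZX$ solves \eqref{LXw} with the data
\[
\mathcal L_Zf_1-(\mathcal L_Zg)X_{tt}-2(\mathcal L_Zk)X_t,\qquad w^{-1}\bigl(Z(wf_2)-\kappa(Zh)\mathfrak dX\bigr).
\]
Here $Zw/w$ and $Zh/w$ are smooth. By induction, all $Z^\beta X$ are bounded in $L^2(\rho_0dy)$. The Sobolev inequality on the sets $\{r<z<2r\}$, rescaled in $z$, gives $X\in\cO(z^{-(\alpha+1)/2})$.

\medskip\noindent{\bf Removing the weight.}
In the coordinates $(y',z)$, the definition of $q$ is
\begin{equation}\label{X3}
\dz(z^\alpha\omega X^3)=z^{\alpha-1}\bigl(\alpha\omega J^\kappa q-z\,\partial_a(\omega X^a)\bigr).
\end{equation}
Suppose that $X\in\cO(z^{-d})$ with $0<d\le(\alpha+1)/2$, and let $d'=\max(d-\frac12,0)<\alpha$. By \eqref{LX}, $\nabla q\in\cO(z^{-d})$, so $q\in\cO(z^{-d'})$. The right-hand side of \eqref{X3} is then in $\cO(z^{\alpha-1-d'})$ and is integrable. Thus $z^\alpha\omega X^3$ has a limit at $z=0$. This limit vanishes, because $\int\rho_0\phi\,\mathfrak dX=-\int\rho_0X\cdot\nabla\phi$ for $X\in\mathcal V$ and $\phi\in C^\infty(\overline\Omega)$. Integrating \eqref{X3} gives $X^3\in\cO(z^{-d'})$.

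The first two components of \eqref{LX} form the ordinary differential system
\begin{equation}\label{Xa}
g_{ab}X^b_{tt}+2k_{ab}X^b_t=\partial_aq+\partial_a\bar\eta\cdot f-g_{a3}X^3_{tt}-2k_{a3}X^3_t .
\end{equation}
It yields $X^a\in\cO(z^{-d'})$. After finitely many steps, $X\in\cO(1)$.

We run the argument once more. Equation \eqref{LX} gives $q\in\cO^1(1)$. The bracket in \eqref{X3} is then in $\cO^1(1)$, hence so is $X^3$. Finally, \eqref{Xa} and the hypothesis on $f$ give $X^a\in\cO^1(1)$.
\end{proof}

\begin{proposition}\label{prop:outer}
If $\eta$ is admissible with an error of size $m\le\delta$, then there is a causal $\xi\in\cO^1(m)$ such that $\eta+\xi$ is admissible and has a layer error of size $m$.
\end{proposition}

\begin{proof}
By \eqref{err}, we can write
\[
\sN=\cI(z^\alpha r_0)+\cO(m\nu),\qquad\sT_a=\cI(z^\alpha r_a)+\cO(m\nu),
\]
with $r_0\in\cO(m)$ and $r_a\in\cO^1(m)$. Define $f^c$ in $\mathcal C$ by $\bar n\cdot f^c=-r_0$ and $\partial_a\bar\eta\cdot f^c=-r_a$, and let
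\[
f=\varsigma f^c-(1-\varsigma)\rho_0^{-1}\cR(\eta).
\]
Recall that $\dz\sN=n\cdot\cR$, $\dz\sT_a=\partial_a\eta\cdot\cR$ and $\eta-\bar\eta\in\cO(\delta)$. Hence $f^c+\rho_0^{-1}\cR\in\cO(m\delta)$ for $z_0/3<z<z_0$, and the cut-off only produces errors allowed in \eqref{lerr}. Let $\xi\in\cO^1(m)$ solve \eqref{LE}. Then $\eta+\xi$ is admissible, and in $\{z>z_0/3\}$,
\[
\cR(\eta+\xi)=\cR(\eta)+\rho_0f+\cO(m\delta)\in\cO(m\delta).
\]

The viscous terms of $\sN$ and $\sT$ change by $\cO(m\nu)$. The inviscid part of $\sN$ equals $\cI(z^\alpha n\cdot(\eta_{tt}+\nabla_xh))$. Its derivative at $\bar\eta$ in the direction $\xi$ is therefore $\cI(z^\alpha\bar n\cdot f)$. We compare this derivative with the actual increment from $\eta$ to $\eta+\xi$, using the form \eqref{N}. Since $\nabla(\eta-\bar\eta)\in\cO(\Lambda+\delta)$ and $m\le\delta$, the discrepancy in $|n|^2p$ belongs to $\cO(m(\Lambda+\delta)z^{\alpha+1})$. Since $\eta-\bar\eta\in\cO(\delta)$ and $\cI\Lambda\le\delta$, the discrepancy in the two integrals belongs to $\cO(m\delta z^{\alpha+1})$. This proves \eqref{lerr} for $\sN$.

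Similarly, the derivative of $\Theta_a$ at $\bar\eta$ is $\partial_a\bar\eta\cdot f$, and \eqref{Theta} gives
\begin{align*}
&\Theta_a(\eta+\xi)-\Theta_a(\eta)-\partial_a\bar\eta\cdot f\\
&\quad=\partial_a\xi\cdot(\eta+\xi-\bar\eta)_{tt}+\partial_a(\eta-\bar\eta)\cdot\xi_{tt}+\cO\bigl(mz(\Lambda+\delta)\bigr)\\
&\quad\in\cO^1(m\delta)+\cO\Bigl(\frac{m\delta^2}{z+\delta}\Bigr).
\end{align*}
Multiplying by $z^\alpha$ and applying $\cI$ gives \eqref{lerr} for $\sT$, since $\cI(z^\alpha/(z+\delta))\le z^\alpha/\alpha$.
\end{proof}

\section{{\it A priori} estimates}\label{sec:apriori}

Let $\eta=\eta^k$ with $\delta^k\le\nu$. The linearization of \eqref{weak} at $\eta$ is
\begin{equation}\label{L}
\langle L\xi,\varphi\rangle=\langle\rho_0\xi_{tt},\varphi\rangle+Q_\eta(\xi,\varphi)+\nu\mathfrak a_\eta(\xi_t,\varphi)+\nu\int_\Omega\mathbb B_1\nabla\xi:\nabla\varphi\,dy,
\end{equation}
where $\mathbb B_1\in\cO(1)$. In this section we bound $L^{-1}$ by a power of $\nu^{-1}$. Formula \eqref{Q} cannot be used directly, since $\nabla_x^2h$ is not uniformly bounded in the density layer.

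\subsection{A hydrostatic comparison flow}

\begin{lemma}\label{lm:tilde}
There is a flow $\tilde\eta\in\cO^1(1)$, equal to $\eta$ for $z\ge2\delta$, such that
\begin{equation}\label{tilde}
\nabla(\tilde\eta-\eta)\in\cO(\theta),\qquad\nabla^2\tilde\eta\in\cO\Bigl(\frac1{z+\ell}\Bigr),\qquad\tilde J\in\cO^1(1),\qquad\tilde J\gtrsim1 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\sN\in\cO(\nu)$, \eqref{N} gives the approximate hydrostatic balance
\[
|n|^2p+\cI(z^\alpha n\cdot\eta_{tt})\in\cO(\nu+z^{\alpha+2}).
\]
Define $j(t,y')$ by $j^{-\gamma}=-(|n|^{-2}n\cdot\eta_{tt})|_{z=0}$. The Euler equation gives $\partial_t^2\eta_*=-J_*^{-\gamma}n_*$. So $j$ is well defined, and $j=J_*+\cO(\delta)$. As $n,\eta_{tt}\in\cO^1(1)$, the balance implies $J^{-\gamma}-j^{-\gamma}\in\cO(z+\nu z^{-\alpha-1})$. This difference is also in $\cO(1)$. Therefore
\begin{equation}\label{sep}
J-j\in\cO(z+\theta),
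\end{equation}
which is the separation of variables $\rho\approx z^\alpha/j$. Let
\[
J^\flat=\zeta(z/\delta)J+(1-\zeta(z/\delta))\,j .
\]
Then $J^\flat\gtrsim1$. By \eqref{sep} and the comparison of $z$ with $\theta$ after \eqref{weights}, we have $J^\flat-j\in\cO(z)$ and $J^\flat-J\in\cO(\theta)$. In particular, $J^\flat\in\cO^1(1)$. Define
\[
\tilde F=\zeta(z/\ell)\Bigl(F-\frac{Jn}{|n|^2}\Bigr)+\frac{J^\flat n}{|n|^2},\qquad\tilde\eta=\eta-\int_z^{z_0}(\tilde F-F)\,dz' .
\]
The difference $\tilde F-F$ lies in $\cO(\theta)$ and vanishes for $z\ge2\delta$. By \eqref{weights}, $\tilde\eta-\eta\in\cO((z+\ell)\theta)\subset\cO(\ell)$. This proves the first claim in \eqref{tilde}.

For $z\le\ell$ we have $\tilde F=jn/|n|^2\in\cO^1(1)$, while $\tilde F\in\cO(1)$ everywhere. Thus $\dz\tilde F\in\cO((z+\ell)^{-1})$, which gives the second claim. Finally,
\[
\tilde J=\tilde n\cdot\tilde F=J^\flat+(\tilde n-n)\cdot\tilde F,\qquad\tilde n-n\in\cO(\ell)\cap\cO^1(1).
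\]
So $\tilde J-J^\flat\in\cO(\ell)\cap\cO^1(1)$, and the remaining claims follow.
\end{proof}

\subsection{Basic energy}

Norms in time are taken over $(-\tau,T)$.

\begin{proposition}\label{prop:energy}
For every causal $R\in L^2_t(H^1)^*$, the equation $L\xi=R$ has a unique causal solution $\xi\in H^1_tH^1$, and
\[
\|\xi\|_{H^1_tH^1}\lesssim\nu^{-1}\|R\|_{L^2_t(H^1)^*}.
\]
\end{proposition}

\begin{proof}
For fixed $\nu$, existence and uniqueness follow from Galerkin's method, the test function $\xi_t$, and \eqref{korn}. The solution has $\rho_0\xi_{tt}\in L^2_t(H^1)^*$. It remains to prove the bound.

The coefficients of $Q_\eta$ are $z^{\alpha+1}J^{-\gamma}$ times polynomials in $\nabla\eta$ and $J^{-1}$. Since $z^{\alpha+1}\theta\le\nu$, \eqref{tilde} implies
\begin{equation}\label{QQ}
|Q_\eta(\xi,\varphi)-Q_{\tilde\eta}(\xi,\varphi)|\lesssim\nu\|\nabla\xi\|_{L^2}\|\nabla\varphi\|_{L^2}.
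\end{equation}
In the rest of the proof, $\nabla_x,h,\cD$ and $M$ refer to $\tilde\eta$. By \eqref{tilde},
\begin{equation}\label{gradh}
\nabla_xh=\tilde J^{-\gamma}\tilde n+z\nabla_x\tilde J^{-\kappa}=\tilde J^{-\gamma}\tilde n+\cO(z)\in\cO^1(1).
\end{equation}
Hence \eqref{Q} applies to $\tilde\eta$, with $|\nabla_x^2h|\lesssim1$. Introduce
\[
W=\xi_t-M\xi,\qquad q=\cD\xi,
\]
\[
\mathcal E=\int_\Omega\rho_0\Bigl(|W|^2+|\xi|^2+\frac\alpha hq^2\Bigr)dy+\nu\|\xi\|_{H^1}^2 .
\]
We claim that
\begin{equation}\label{key}
\nu\|M\xi\|_{H^1}^2\lesssim\mathcal E .
\end{equation}
Since $M\in\cO(1)$, only the term $(\dz M)\xi$ in $\mathcal C$ needs attention. We have $|\dz M|\lesssim(z+\ell)^{-1}$. On tangent vectors there is a better bound, because
\[
(\dz M)\partial_a\tilde\eta=\partial_a\tilde F_t-M\partial_a\tilde F\in\cO(1).
\]
Together with \eqref{D} and \eqref{gradh}, this gives
\[
|(\dz M)\xi|\lesssim|\xi|+\frac{|\xi\cdot\tilde n|}{z+\ell},\qquad|\xi\cdot\tilde n|\lesssim|q|+z(|\xi|+|\nabla\xi|).
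\]
For $z\ge\ell$ one has $\nu z^{-2}\le z^{\alpha-1}$. Therefore
\[
\nu\int_{\ell<z<z_0}z^{-2}|\xi\cdot\tilde n|^2dy\lesssim\int_\Omega z^{\alpha-1}q^2dy+\nu\|\xi\|_{H^1}^2\lesssim\mathcal E .
\]
For $z<\ell$ we apply
\[
\ell^{-2}\int_0^\ell\phi^2dz\lesssim\ell^{-2}\int_\ell^{2\ell}\phi^2dz+\int_0^{2\ell}|\dz\phi|^2dz
\]
to $\phi=\xi\cdot\tilde n$, recalling that $\tilde n\in\cO^1(1)$. This proves \eqref{key}.

From $\partial_t((\nabla\tilde\eta)^{-1}\xi)=(\nabla\tilde\eta)^{-1}W$ and \eqref{D}, we get $q_t=\cD W+(h_t/h)q$. Also,
\[
\xi_{tt}=W_t+MW+(M^2+M_t)\xi .
\]
The coefficients $h_t/h$, $M$ and $M_t$ are uniformly bounded. For fixed $\nu$, $M$ is Lipschitz, so $W\in L^2_tH^1$ is an admissible test function in \eqref{L}. Using \eqref{Q} and \eqref{QQ}, we obtain
\begin{align*}
&\frac12\frac d{dt}\int_\Omega\rho_0\Bigl(|W|^2+\frac\alpha hq^2\Bigr)dy+\nu\mathfrak a_\eta(W,W)\\
&\qquad\le C\mathcal E+C\bigl(\nu\|\xi\|_{H^1}+\nu\|M\xi\|_{H^1}+\|R\|_{(H^1)^*}\bigr)\|W\|_{H^1}.
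\end{align*}
By $\xi_t=W+M\xi$ and \eqref{key}, the derivative of the remaining part of $\mathcal E$ is at most $C\mathcal E+2\nu\|\xi\|_{H^1}\|W\|_{H^1}$. Then \eqref{korn}, \eqref{key} and Young's inequality yield
\[
\frac d{dt}\mathcal E+c\nu\|W\|_{H^1}^2\le C\mathcal E+C\nu^{-1}\|R\|_{(H^1)^*}^2,
\]
with $c,C$ independent of $\nu$. Gr\"onwall's inequality and \eqref{key} now give
\[
\nu\int_{-\tau}^T\bigl(\|\xi\|_{H^1}^2+\|\xi_t\|_{H^1}^2\bigr)dt\lesssim\nu^{-1}\|R\|^2_{L^2_t(H^1)^*}.\qedhere
\]
\end{proof}

\subsection{The conormal and pointwise estimates}

From now on, a loss of powers of $\nu$ is harmless. With $N$ as in Theorem \ref{thm:main}, define on $(-\tau,T)\times\Omega$ the norms
\begin{gather*}
\|f\|_{\mathcal A}=\sum_{|\beta|\le2N}\|Z^\beta f\|_{L^2}+\sum_{|\beta|\le N}\|Z^\beta f\|_{L^\infty},\\
\|\xi\|_{\mathcal X}=\|(\xi,\xi_t,\nabla\xi,\nabla\xi_t)\|_{\mathcal A}.
\end{gather*}

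\begin{proposition}\label{prop:linear}
There is $K\ge1$, depending on $N$ but not on $k$, with the following property. If $f,G$ are causal and $\langle R,\varphi\rangle=\int(f\cdot\varphi+G:\nabla\varphi)\,dy$, then the causal solution of $L\xi=R$ satisfies
\[
\|\xi\|_{\mathcal X}\le C_k\,\nu^{-K}\|(f,G)\|_{\mathcal A}.
\]
\end{proposition}

\begin{proof}
Normalize $\|(f,G)\|_{\mathcal A}=1$, and write
\[
\langle L\xi,\varphi\rangle=\langle\rho_0\xi_{tt},\varphi\rangle+\int_\Omega(\nu\mathbb A\nabla\xi_t+\mathbb B\nabla\xi):\nabla\varphi\,dy,
\]
with $\mathbb A\in\cO(1)$ and $\mathbb B\in\cO(\nu+z^{\alpha+1})$. The first term is invariant under backward time translations and under the flows of the spatial fields in $\mathcal Z$. By difference quotients, $Z\xi$ therefore solves the same equation with a new source. That source consists of $Zf,ZG$ and $\cO(1)$ multiples of $f,G,\nabla\xi,\nabla\xi_t$. Proposition \ref{prop:energy} and induction give
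\begin{equation}\label{conormal}
\|Z^\beta\xi\|_{H^1_tH^1}\lesssim\nu^{-|\beta|-1},\qquad|\beta|\le2N .
\end{equation}
Since $[Z,\nabla]$ is a first order operator with smooth coefficients, this controls the $L^2$ part of $\|\xi\|_{\mathcal X}$.

On $\{z\ge\ell\}$, three ordinary derivatives are bounded by $C\ell^{-3}$ times conormal derivatives of order at most three. The $L^\infty$ part of the norm on this set follows from \eqref{conormal} and the Sobolev inequality in four variables, as $N+3\le2N$.

It remains to treat $\{z\le\ell\}$. The embedding $H^1_zH^2_{t,y'}\subset L^\infty$ and \eqref{conormal} bound $Z^\beta\xi$ and $Z^\beta\xi_t$ by $C\nu^{-2N-1}$ for $|\beta|\le N+1$. For $P=\nu\mathbb A\nabla\xi_t+\mathbb B\nabla\xi-G$, the equation and its natural boundary condition give
\begin{equation}\label{intlin}
P\nabla w=\cI(\rho_0\xi_{tt}-f-\dv'P).
\end{equation}
The conormal derivatives of order at most $N$ of the right-hand side are bounded by $C\nu^{-2N-1}$. This follows from \eqref{conormal}, the Cauchy--Schwarz inequality in $z$, and $H^2_{t,y'}\subset L^\infty$. The coefficient of $\nu\dz\xi_t$ on the left is
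\begin{equation}\label{matrix}
J^{-1}\bigl(\mu|n|^2\mathbb I+(\mu+\lambda)n\otimes n\bigr),
\end{equation}
whose inverse is in $\cO(1)$. Moreover, $\mathbb B\in\cO(\nu)$ for $z\le\ell$. Thus \eqref{intlin} takes the form
\[
\partial_t(\dz\xi)=B\,\dz\xi+H,\qquad B\in\cO(1),\qquad|Z^\beta H|\lesssim\nu^{-2N-2}\quad(|\beta|\le N).
\]
Gr\"onwall's inequality bounds $Z^\beta\dz\xi$ and $Z^\beta\dz\xi_t$ by $C\nu^{-2N-2}$ for $|\beta|\le N$. Since $\ell\ge\nu$, we may take $K=2N+4$.
\end{proof}

\section{Existence and convergence of the viscous solutions}\label{sec:exist}

We now prove Theorem \ref{thm:main}. Fix $k$ with $k\ge(\alpha+2)(2K+2)$, so that $\delta^k\le\nu^{2K+2}$, and let $\eta=\eta^k$.

\subsection{The fixed point argument}

Denote the left-hand side of \eqref{weak}, evaluated at $\eta$, by $\langle R_0,\varphi\rangle$. Write $\varsigma\varphi=\varphi^0n+\varphi^a\partial_a\eta$. Integration by parts and \eqref{column} give
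\[
\langle R_0,\varphi\rangle=\int_\Omega(1-\varsigma)\cR\cdot\varphi\,dy-\int_{\mathcal C}\bigl(\sN\,\dz(\omega\varphi^0)+\sT_a\dz(\omega\varphi^a)\bigr)\frac{dy}\omega,
\]
the boundary terms having cancelled. Since $n,\partial_a\eta\in\cO^1(1)$, the functional $R_0$ has the form required in Proposition \ref{prop:linear}, with causal $f,G\in\cO(\nu^{2K+2})$.

The flow $\eta+\xi$ solves \eqref{weak} if and only if
\begin{equation}\label{fix}
\langle L\xi,\varphi\rangle=-\langle R_0,\varphi\rangle+\int_\Omega\Psi(\xi):\nabla\varphi\,dy,
\end{equation}
where $\Psi(\xi)=\Pi(\eta+\xi)-\Pi(\eta)-d\Pi(\eta)\xi$. This remainder is a smooth function of $(\nabla\xi,\nabla\xi_t)$ in a neighborhood of zero which does not depend on $\nu$. It vanishes to second order, and its dependence on $(t,y)$ is of class $\cO(1)$. In a product of conormal derivatives of total order at most $2N$, at most one factor has order greater than $N$. The chain rule therefore yields, for small $\xi,\xi'\in\mathcal X$,
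\[
\|\Psi(\xi)-\Psi(\xi')\|_{\mathcal A}\lesssim(\|\xi\|_{\mathcal X}+\|\xi'\|_{\mathcal X})\|\xi-\xi'\|_{\mathcal X}.
\]
Consider the set of causal $\xi$ with $\|\xi\|_{\mathcal X}\le\nu^{K+1}$, and apply $L^{-1}$ to the right-hand side of \eqref{fix}. By Proposition \ref{prop:linear}, the resulting map takes values of norm $O(\nu^{K+2})$ and has Lipschitz constant $O(\nu)$. For small $\nu$ it has a fixed point $\xi$. We set $\eta^\nu=\eta^k+\xi$.

\subsection{Regularity, uniqueness and convergence}

The bounds in part I follow from the admissibility of $\eta^k$, the size of $\xi$, and Lemma \ref{lm:korn}. They show that the equations hold classically in the interior. In $\mathcal C$, \eqref{weak} gives
\[
\Pi\nabla w=-\cI(\rho_0\eta^\nu_{tt}+\dv'\Pi),
\]
whose right-hand side is Lipschitz in $y$. Inverting the matrix \eqref{matrix} turns this identity into an ordinary differential equation in $t$ for $\dz\eta^\nu$. The other quantities in that equation, namely $\partial_a\eta^\nu$, $\partial_av^\nu$, $z^{\alpha+1}$ and the Euler data, are Lipschitz in $y$. Hence $\nabla\eta^\nu$ and $\nabla v^\nu$ are Lipschitz on $\overline\Omega$ for each $\nu$, and the stress condition holds pointwise. So $\eta^\nu$ is a classical solution of \eqref{LNS} on $[0,T]$.

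Let $\xi'$ be the difference between $\eta^\nu$ and another solution with the same data in the stated class. For fixed $\nu$,
\[
|\langle\rho_0\xi'_{tt},\varphi\rangle+\nu\mathfrak a_{\eta^\nu}(\xi'_t,\varphi)|\le C\|\nabla\xi'\|_{L^2}\|\nabla\varphi\|_{L^2}.
\]
Taking $\varphi=\xi'_t$ and using \eqref{korn} and Gr\"onwall's inequality gives $\xi'=0$.

The first two estimates in part II follow from $\eta^k-\bar\eta\in\cB(1)+\cO^1(\delta)$. As for $J^\nu$, the first shear layer changes $J$ by $\cO(\delta)$, by \eqref{dJ}. All later corrections have gradients of size $O(\delta)$. Hence
\begin{equation}\label{Jnu}
J^\nu=\bar J+\varsigma\bar J\bigl((1+U)^{1/\gamma}-1\bigr)+O(\delta),
\end{equation}
where $U\in\cO(\theta)$ solves \eqref{ode} for $\eta=\bar\eta$. This gives the third estimate. In Lagrangian coordinates it implies $|h^\nu-\bar h|\lesssim z(\theta+\delta)\lesssim\delta$. The Eulerian statement follows because $\bar u,\bar h$ are Lipschitz and $|\eta^\nu-\bar\eta|\lesssim\delta$. This completes the proof of Theorem \ref{thm:main}. \qed

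\section{The rate of convergence and the density profile}\label{sec:sharp}

In this last section we prove Theorem \ref{thm:layers}.

\medskip\noindent{\bf Proof of part I.}
Fix $t=t_0$. Choose $a$ such that $\mathbf t=\partial_a\eta_*(t_0,y_0)$ satisfies $b_0:=\mathbf t\cdot S_*e\neq0$, where $e$ and $S_*$ are also evaluated at $(t_0,y_0)$. For the exact solution, $\sT_a=0$. Moreover, $|\Theta_a|\lesssim z+\delta$, by \eqref{Theta}, Theorem \ref{thm:main} and $\partial_a\eta_*\cdot\partial_t^2\eta_*=0$. Since $\chi(t_0)=1$, the non-integral terms in \eqref{T} add up to $-\nu\,\partial_a\eta^\nu\cdot S^\nu n^\nu$. Therefore
\begin{equation}\label{shear}
|\partial_a\eta^\nu\cdot S^\nu n^\nu|\lesssim\nu^{-1}z^{\alpha+1}(z+\delta)+z .
\end{equation}

Let $x_0=\eta^\nu(t_0,y_0)$ and $0<\epsilon<1$. For small $\nu$, the segment $\{x_0+re:0<r\le\epsilon\delta\}$ lies in $\Omega^\nu(t_0)$, because the boundary is $C^1$-close to the Euler boundary and $e$ points inward. By Lemma \ref{lm:korn}, its preimage lies within distance $C\epsilon\delta$ of $y_0$. On the segment, \eqref{shear} and $(\partial_a\eta^\nu\cdot\nabla_x)u^\nu=\partial_av^\nu$ give
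\[
|\mathbf t\cdot S(u^\nu)e|\lesssim\epsilon^{\alpha+1}+\delta,\qquad|(\mathbf t\cdot\nabla_x)(u^\nu-\bar u)|\lesssim\delta .
\]
Since $\mathbf t\cdot e=0$, it follows that
\[
\mu\,(e\cdot\nabla_x)\bigl(\mathbf t\cdot(u^\nu-\bar u)\bigr)=-b_0+O(\epsilon^{\alpha+1}+\delta).
\]
Fix $\epsilon$ small, independently of $\nu$. Then $\mathbf t\cdot(u^\nu-\bar u)$ varies by at least $|b_0|\epsilon\delta/(2\mu)$ along the segment, which proves the lower bound.

\medskip\noindent{\bf Proof of part II.}
For $\eta=\bar\eta$, the coefficients in \eqref{ode} satisfy $p=p_0+O(z^{\alpha+2})$ and $r=r_0+O(\nu z)$, where
\[
p_0=\frac{z^{\alpha+1}}{(\alpha+1)J_*^\gamma},\qquad r_0=-\nu\chi\,e\cdot S_*e .
\]
The function $U_0=Y(t,y',z^{\alpha+1}/\nu)-1$ solves \eqref{ode} with $(p_0,r_0)$ in place of $(p,r)$. As before, $|U_0|\lesssim\theta$ and $1+U_0\gtrsim1$. The difference $U-U_0$ solves \eqref{ode} with right-hand side
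\[
(r-r_0)(1+U_0)-(p-p_0)U_0=O(\nu z).
\]
Hence $|U-U_0|\lesssim z\theta\lesssim\ell\le\delta$. Since $U=O(\nu)$ where $\varsigma\neq1$, the claim follows from \eqref{Jnu}. \qed

\end{document}
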